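# A negative solution to Gardner's perimeter problem in $\mathbb R^3$

Claude

*Autonomous unpublished manuscript*

## Introduction

An origin-symmetric convex body in $\mathbb R^3$ is determined by the areas of its projections, by the perimeters of its projections, and by the areas of its central sections. These classical theorems of Minkowski, Funk and Aleksandrov are at the base of geometric tomography (see [G2, Chs. 3 and 7]). The remaining measurement is the subject of a problem of Gardner [G2, Problem 7.6]:

*Let $K$ and $L$ be origin-symmetric convex bodies in $\mathbb R^3$ such that*
$$\operatorname{perimeter}(K\cap H)=\operatorname{perimeter}(L\cap H)$$
*for every plane $H$ through the origin. Must $K=L$?*

For volumes of sections, the theory has gone from uniqueness to comparison. The Busemann-Petty problem has a positive answer in dimensions three [G1] and four [Z], and a negative answer in higher dimensions (see [GKS]). Its last open cases for lower-dimensional sections were recently settled by Lin, Liu and Xiong [LLX]. All this work uses the fact that the volume of a section is a linear transform of a power of the radial function.

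The perimeter is not such a transform, and even uniqueness has been known only in special classes. Howard, Nazarov, Ryabogin and Zvavitch treated pairs of $C^1$ bodies of revolution, and Rusu treated analytic deformations of the ball (see the account in [Y]). Yaskin [Y] proved uniqueness for pairs of polytopes.

We show that the answer to Gardner's problem is negative. The two bodies can be taken with real-analytic boundaries of positive curvature, one of them a body of revolution and the other not (Theorem 8).

The derivative of the perimeter function with respect to the body is a spherical Radon transform with a positive weight. Weighted Radon transforms can fail to be injective [B], but here the weight is dictated by the body. We study it for the convex hull of the unit ball and two small balls. On the fourth angular harmonic, the transform reduces to a $2\times2$ matrix. For a suitable slope, the conical part of the boundary has a pair of nonreal characteristic exponents, so the determinant of this matrix oscillates as the small balls shrink. A change of sign forces a bifurcation, which gives the counterexample.

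The reduction of rotation invariant Radon transforms to Abel equations goes back to Cormack [C] and Quinto [Q2]. That complex exponents at a singular solution can cause nonuniqueness is familiar from nonlinear elliptic equations [JL]. The bifurcation theorem we use is due to Fitzpatrick and Pejsachowicz [FP1], [FP2].

## 1. The perimeter function and weighted Radon transforms

All bodies are convex and origin-symmetric. A body is called *regular* if its boundary is $C^\infty$ and has positive Gauss curvature. Let $\Sigma=\{(x,\xi)\in S^2\times S^2:x\perp\xi\}$. For a function $w$ on $\Sigma$, put
$$(\mathrm R_wf)(\xi)=\int_{S^2\cap\xi^\perp}w(x,\xi)f(x)\,dx .$$
The spherical Radon transform $\mathrm R=\mathrm R_1$ annihilates odd functions. Its eigenvalue on harmonics of even degree $l$ has modulus comparable to $(1+l)^{-1/2}$. Hence it is an isomorphism $H^s_e\to H_e^{s+1/2}$ between Sobolev spaces of even functions on $S^2$. Set
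$$\mathcal X=H_e^{24},\qquad \mathcal Y=H_e^{24+1/2}.$$

Let $\partial$ denote differentiation on $\Sigma$ as $x$ moves with velocity $\xi\times x$. If $K$ has radial function $\rho$, the perimeter of $K\cap\xi^\perp$ is
$$P(\rho)(\xi)=\int_{S^2\cap\xi^\perp}\sqrt{\rho^2+(\partial\rho)^2}\,dx .$$

LEMMA 1. *The map $P$ is real-analytic from $\{\rho\in\mathcal X:\rho>0\}$ to $\mathcal Y$. Its derivative at the radial function $\rho$ of $K$ is $A_K=\mathrm R_{\rho k}$, where $k(x,\xi)$ is the curvature of the boundary of $K\cap\xi^\perp$ at $\rho(x)x$.*

*Proof.* Extend $w\in C^8(\Sigma)$ to a periodic function on $\mathbb R^6$ and expand it in a Fourier series. Each term is a function of $x$ times a function of $\xi$. Summing the resulting bounds gives
$$\|\mathrm R_wf\|_{H^{1/2}}\le C\|w\|_{C^8}\|f\|_{L^2}. \tag{1}$$

Infinitesimal rotations commute with $\partial$ and with integration over great circles. If $Z^\alpha$ is a product of at most 24 of them, then $Z^\alpha P(\rho)$ is therefore a sum of terms
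$$\int_{S^2\cap\xi^\perp}G(\rho,\partial\rho)\prod_i\partial^{\,n_i}Z^{\alpha_i}\rho\;dx,\qquad n_i\in\{0,1\},\quad\sum_i|\alpha_i|=|\alpha|,$$
with $G$ analytic on $(0,\infty)\times\mathbb R$. Let $\alpha_1$ be the longest index, so that the others have length at most 12. Integrate by parts if $n_1=1$. The term becomes $\mathrm R_w(Z^{\alpha_1}\rho)$, or $\mathrm R_w1$ if $\alpha$ is empty, where $w$ involves derivatives of $\rho$ of order at most 14. Since $H^{24}\subset C^{22}$, the map $\rho\mapsto w\in C^8$ is analytic. By (1), every $Z^\alpha P$ is analytic with values in $H^{1/2}$. This proves the first assertion.

Differentiating $P$ and integrating by parts gives the weight
$$\rho\,\frac{\rho^2+2(\partial\rho)^2-\rho\,\partial^2\rho}{(\rho^2+(\partial\rho)^2)^{3/2}}=\rho k. \qquad\square$$

LEMMA 2. *If $K$ is regular, then $(1-t)A_K+t\mathrm R:\mathcal X\to\mathcal Y$ is Fredholm of index zero for $0\le t\le1$. If $f\in\mathcal X$ and $A_Kf$ is smooth, then $f$ is smooth.*

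*Proof.* These operators have the form $\mathrm R_w$ with $w$ smooth, positive, and even in each variable. The operator $\mathrm R\mathrm R_w$ has kernel
$$\frac2{|x\times y|}\,w\Big(x,\frac{x\times y}{|x\times y|}\Big).$$
On the projective plane it is thus a pseudodifferential operator of order $-1$, whose principal symbol is a positive multiple of $w(x,\zeta/|\zeta|)/|\zeta|$ (see [Q1]). Ellipticity gives the Fredholm property and the regularity. The index is that of $\mathrm R$. $\square$

## 2. The derivative at a body of revolution

Let $K$ be a body of revolution about the $x_3$-axis. Represent directions by points $(y,1)$, where $y\in\mathbb R^2$ has polar coordinates $(r,\vartheta)$, and put $\varphi(r)=\|(y,1)\|_K$. The pole is $r=0$ and the equator is $r=\infty$.

A central plane corresponds to a line in the $y$-plane. Let $p$ be its distance from the origin and $t$ the arclength along it, so that $r^2=p^2+t^2$. In orthonormal coordinates, the upper half of the boundary of the section is the curve $(t,\sqrt{1+p^2})/\varphi$. With $u=p/r$, its curvature is
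$$k(p,r)=\sqrt{1+p^2}\;\varphi^3\,\big((1-u^2)\varphi''+u^2\varphi'/r\big)\,D^{-3/2},$$
where
$$D=u^2\varphi^2+(1-u^2)\big((\varphi-r\varphi')^2+\varphi'^2\big).$$
Define
$$W(p,r)=\frac{k(p,r)\sqrt{1+r^2}}{k(r,r)\sqrt{1+p^2}}=\Big(u^2+(1-u^2)\frac{r\varphi''}{\varphi'}\Big)\Big(\frac{\varphi^2}{D}\Big)^{3/2}. \tag{2}$$

For even $m\ge0$, let $\mathcal X_m\subset\mathcal X$ and $\mathcal Y_m\subset\mathcal Y$ consist of the functions that are $\cos m\vartheta$ times a function of latitude. If $K$ is regular, $A_K$ maps $\mathcal X_m$ to $\mathcal Y_m$. By the homotopy in Lemma 2, it has index zero there, and also on every closed sum of these spaces. With $T_m$ the Chebyshev polynomial, we have
$$A_K(f(r)\cos m\vartheta)=4(1+p^2)(B_mv)(p)\cos m\vartheta,$$
where $v=f\rho\,k(r,r)(1+r^2)^{-3/2}$ and
$$(B_mv)(p)=\int_p^\infty v(r)\,T_m(p/r)\,W(p,r)\,\frac{dr}{\sqrt{1-p^2/r^2}} .$$

We use the following form of Abel inversion.

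LEMMA 3. *Let $\mu(z,r)$ be measurable on $[0,1]\times(0,b]$ and $C^1$ in $z$, with $\mu(1,r)=1$ and $|\mu_z|\le C_0$. Let $g(p)=\sqrt{b^2-p^2}\,\gamma(p^2)$ with $\gamma\in C^1$. On every interval $[r_0,b]$ with $r_0>0$, the equation*
$$\int_p^bv(r)\,\mu(p^2/r^2,r)\frac{dr}{\sqrt{1-p^2/r^2}}=g(p)$$
*has a unique bounded solution. It satisfies $|v(r)|\le Cr^{-C_0}$, with $C$ independent of $r_0$.*

*Proof.* Apply the injective Abel transform $g\mapsto\Gamma(s)=\int_s^bg(p)\,p\,(p^2-s^2)^{-1/2}dp$. On the left, substitute $p^2=r^2\cos^2\theta+s^2\sin^2\theta$. Differentiation in $s$ then gives the equivalent equation
$$v(s)=-\frac{2\Gamma'(s)}{\pi s}+\frac4\pi\int_s^bv(r)\int_0^{\pi/2}\mu_z\Big(\cos^2\theta+\frac{s^2}{r^2}\sin^2\theta,\,r\Big)\sin^2\theta\,d\theta\,\frac{dr}r. \tag{3}$$
The first term is bounded, because
$$\Gamma(s)=(b^2-s^2)\int_0^{\pi/2}\gamma(b^2\cos^2\theta+s^2\sin^2\theta)\sin^2\theta\,d\theta .$$
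The Neumann series and Gronwall's inequality finish the proof. $\square$

Since $T_4(u)=8u^4-8u^2+1$, we have
$$\int_0^1\frac{u^qT_4(u)}{\sqrt{1-u^2}}\,du=\omega(q)S(q),\qquad \omega(q)=\int_0^1\frac{u^q\,du}{\sqrt{1-u^2}},\quad S(q)=\frac{q(q-2)}{(q+2)(q+4)}. \tag{4}$$

Call $K$ *admissible* if $\varphi$ is $C^{1,1}$ and there are $0<r_1<r_2$ such that the boundary of $K$ lies on the unit sphere for $r\ge r_2$, and on a sphere centered on the axis for $r\le r_1$. If the latter has radius $\eta$ and center $(0,0,z_0)$, its sections have squared radius $\eta^2-z_0^2p^2/(1+p^2)$. Hence
$$W=\sqrt{\frac{1+r^2}{1+p^2}}\quad(r\ge r_2),\qquad W=\sqrt{\frac{1-cr^2}{1-cp^2}}\quad(r\le r_1),\qquad c=\frac{z_0^2}{\eta^2}-1. \tag{5}$$
By (4) and (5), every bounded $v$ supported in $[0,r_1]$ satisfies
$$\int_0^{r_1}p^j\sqrt{1-cp^2}\,(B_4v)(p)\,dp=0,\qquad j=0,2. \tag{6}$$

For $\beta\in\mathbb R^2$, let
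$$v_\beta(r)=\frac{\beta_1r^{-2}+\beta_2r^{-4}}{\sqrt{1+r^2}},\qquad r\ge r_2 .$$
By (4), $B_4v_\beta=0$ for $p\ge r_2$. For $x=p/r_2<1$, integration gives
$$B_4(v_\beta1_{r>r_2})(p)=\sqrt{\frac{1-x^2}{1+p^2}}\,\Big(\frac{\beta_1}{r_2}(1-2x^2)+\frac{\beta_2}{3r_2^3}(1-4x^2)\Big). \tag{7}$$
By Lemma 3, $v_\beta$ extends uniquely to a locally bounded solution of $B_4v_\beta=0$ on $(0,\infty)$. Define a $2\times2$ matrix $M_K$ by
$$(M_K\beta)_j=\int_0^{r_1}p^j\sqrt{1-cp^2}\;B_4(v_\beta1_{r>r_1})(p)\,dp,\qquad j=0,2. \tag{8}$$
It does not depend on the choice of $r_1$, by (6), or of $r_2$, by uniqueness.

For $f(r)\cos4\vartheta\in\mathcal X_4$, define $Jf=(\beta_1,\beta_2)$ by the Taylor expansion at the equator,
$$\frac{f(r)}{1+r^2}=\beta_1r^{-2}+\beta_2r^{-4}+O(r^{-6}).$$
Choose $e_0,e_2\in C_c^\infty(0,r_1)$ with $\int p^ie_j\,dp=\delta_{ij}$ for $i,j\in\{0,2\}$. Define $E_K:\mathbb R^2\to\mathcal Y_4$ by
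$$E_K\gamma=\frac{4(1+p^2)}{\sqrt{1-cp^2}}\,(\gamma_0e_0+\gamma_2e_2)\cos4\vartheta .$$

LEMMA 4. *Let $K$ be regular and admissible. Then $A_K:\mathcal X_0\to\mathcal Y_0$ is an isomorphism, and so is*
$$\mathcal A_K:\mathcal X_4\oplus\mathbb R^2\to\mathcal Y_4\oplus\mathbb R^2,\qquad\mathcal A_K(f,\gamma)=(A_Kf-E_K\gamma,\;Jf).$$
*Moreover, $A_Kf=E_K\gamma$ implies $\gamma=M_KJf$.*

*Proof.* Suppose that $A_Kf=E_K\gamma$. Then $B_4v=0$ for $p\ge r_1$. By Lemma 2, $f$ is smooth, so $f(r)/(1+r^2)$ has an asymptotic expansion $\sum_{j\ge1}\beta_jr^{-2j}$. Its $j$th term contributes $\beta_j\omega(2j-2)S(2j-2)p^{1-2j}$ to the expansion of $\sqrt{1+p^2}\,B_4v$. Thus $\beta_j=0$ for $j\ge3$.

The function
$$\Big(\frac{f(r)}{1+r^2}-\beta_1r^{-2}-\beta_2r^{-4}\Big)\cos4\vartheta$$
therefore decreases faster than every power of $r$, and its integrals over lines with $p>r_2$ vanish. By Helgason's support theorem [H, Ch. I], it vanishes for $r>r_2$. Lemma 3 now gives $v=v_{Jf}$ for $r\ge r_1$, and (6) and (8) give $\gamma=M_KJf$.

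If also $Jf=0$, then $\gamma=0$, and Lemma 3 gives $f=0$. So $\mathcal A_K$ is injective. For $m=0$ the factor $S$ is absent, so the same argument forces every $\beta_j$ to vanish and shows that $A_K$ is injective on $\mathcal X_0$. Both operators have index zero. $\square$

## 3. The convex hull of three balls

Fix $a>0$, and put $\ell=\sqrt{1+a^2}$ and $\kappa=a^2/(1+a^2)$. For $0<\eta<1$, let $K_\eta$ be the convex hull of the unit ball and the two balls of radius $\eta$ centered at $(0,0,\pm\ell(1-\eta))$. This body is admissible, with
$$r_2=a,\qquad r_1=a\varepsilon,\qquad\varepsilon=\frac\eta{\ell^2-a^2\eta}.$$
Note that $cr_1^2\to\kappa$ as $\eta\to0$. Between $r_1$ and $r_2$ the boundary is the cone $\varphi=(1+ar)/\ell$.

In this section we replace $p,r$ by $ap,ar$, so that the cone is $\varepsilon\le r\le1$. On the cone, $D=1-\lambda(r)u^2$ and $T_4(u)W=\mu_{\lambda(r)}(u^2)$, where
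$$\lambda(r)=\kappa(1-2r-a^2r^2),\qquad\mu_\lambda(z)=z(8z^2-8z+1)\Big(\frac{1-\lambda}{1-\lambda z}\Big)^{3/2}.$$
For $i=0,2$, let $v_i$ be the solution on $(0,1]$ of
$$\int_p^1v_i(r)\,\mu_{\lambda(r)}(p^2/r^2)\frac{dr}{\sqrt{1-p^2/r^2}}=g_i(p):=p^i\sqrt{\frac{1-p^2}{1+a^2p^2}}. \tag{9}$$
By (7), there is a basis of $\mathbb R^2$, independent of $\eta$, for which the functions $v_\beta$ agree with $v_0$ and $v_2$ on the cone. For $p<\varepsilon$, equation (9) shows that $B_4(v_\beta1_{r>\varepsilon})(p)$ is, up to scale, the negative of the part of the integral in (9) over $[p,\varepsilon]$. Thus $\det M_{K_\eta}$ is a nonzero constant times the determinant of
$$m_{ij}=\int_0^\varepsilon p^j\sqrt{1-ca^2p^2}\int_p^\varepsilon v_i(r)\,\mu_{\lambda(r)}(p^2/r^2)\frac{dr}{\sqrt{1-p^2/r^2}}\,dp,\qquad i,j\in\{0,2\}. \tag{10}$$

The behavior of $v_i$ at zero is governed by the zeros of
$$\Lambda_\kappa(q)=\int_0^1u^{q-2}\mu_\kappa(u^2)\frac{du}{\sqrt{1-u^2}},\qquad\operatorname{Re}q>-1 .$$

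LEMMA 5. *For $0\le\kappa\le\frac12$, the function $\Lambda_\kappa$ has at most two zeros, counted with multiplicity. There is $\kappa_*\in(\frac13,\frac12)$ with the following properties.*

(a) *For $0\le\kappa<\kappa_*$ there are two real zeros $q_-<q_+$ in $[0,2]$, and $q_+=2$ when $\kappa=0$.*

(b) *For $\kappa=\kappa_*$ there is a double zero $q_*\in(0,1)$.*

(c) *For $\kappa$ slightly larger than $\kappa_*$ there are two nonreal conjugate zeros $q_\pm$ near $q_*$.*

*Proof.* Write $(1-\kappa z)^{-3/2}(1-z)^{-1/2}=\sum d_jz^j$. Then $d_0=1$, $d_1=(1+3\kappa)/2$, and logarithmic differentiation gives
$$d_{j+1}-d_j=\kappa(d_j-d_{j-1})-\frac{1-\kappa}{2j+2}\,d_j .$$
Since $d_2-d_1=(15\kappa^2-6\kappa-1)/8<0$, we get $d_1>d_2>\cdots>0$. Now
$$(1-\kappa)^{-3/2}\Lambda_\kappa(q)=\sum_{j\ge0}\frac{b_j}{q+2j+1},\qquad b_j=d_j-8d_{j-1}+8d_{j-2},$$
with $d_{-1}=d_{-2}=0$. Here $b_0>0$, $b_1<0$, and $b_j>0$ for $j\ge3$, so the coefficients change sign twice. A partial sum with $N+1$ nonzero terms has at most $N$ zeros. At least $N-2$ of them lie in $(-\infty,-1)$, between consecutive poles whose residues have the same sign. Hurwitz's theorem gives the first assertion.

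By (4), for real $q$ the sign of $\Lambda_\kappa(q)$ is that of
$$F_\kappa(q)=\frac{\Lambda_\kappa(q)}{(1-\kappa)^{3/2}\omega(q)}=\sum_{j\ge0}\kappa^j\pi_j(q)S(q+2j),\qquad\pi_j(q)=\prod_{l=1}^j\frac{(2l+1)(q+2l-1)}{2l(q+2l)} .$$
For $0\le q\le2$, this is strictly increasing in $\kappa$. Also $F_0=S$ vanishes at $0$ and $2$ and is negative between them.

The products $\pi_j$ increase with $q$. For $j\ge1$ they satisfy $\pi_j(1)=1$, $\pi_j(\frac12)\le\frac9{10}$ and, by Wallis's formula, $\pi_j(0)>\frac35$. On $[2,\infty)$ the function $S$ increases from $0$ to $1$. On $[0,2]$ we have $S>-\frac3{40}$, because $43q^2-62q+24>0$. Therefore
$$\begin{aligned}
F_{1/3}(1)&\ge-\tfrac1{15}+\tfrac1{35}+\tfrac5{189}+\tfrac{35}{2673}>0,\\
F_{1/3}(\tfrac12)&\le-\tfrac1{15}+\tfrac9{10}\big(\tfrac5{351}+\tfrac5{221}+\tfrac{13}{1071}+\tfrac1{54}\big)<0,\\
F_{1/2}(q)&\ge-\tfrac3{40}+\tfrac35\big(\tfrac1{24}+\tfrac3{80}+\tfrac1{20}\big)>0\qquad(0\le q\le2).
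\end{aligned}$$
In the last two lines, the final fraction accounts for all $j\ge4$.

Let $\kappa_*$ be the supremum of those $\kappa$ for which $F_\kappa$ takes a negative value on $[0,2]$. Then $\frac13<\kappa_*<\frac12$, and (a) holds. The function $F_{\kappa_*}$ has minimum zero at an interior point $q_*$, which is a double zero. Both zeros of $F_{1/3}$ lie in $(0,1)$, and $F_{1/3}(q_*)<0$. This gives (b). For $\kappa>\kappa_*$ there is no zero in $[0,2]$, so (c) follows from Hurwitz's theorem. $\square$

Since $a^2=\kappa/(1-\kappa)$, equation (9) makes sense for all complex $\kappa$ near $[0,\frac12]$. Put
$$\hat v(q)=\int_0^1v(r)r^{q-1}dr,\qquad h_i(q,\kappa)=\Lambda_\kappa(q)\,\hat v_i(q),$$
at first for large $\operatorname{Re}q$. Let $V_\sigma$ be the space of functions on $(0,1]$ with $r^\sigma v\in L^2(dr/r)$.

LEMMA 6. *Let $\kappa_0$ lie in $[0,\kappa_*]$ or slightly above $\kappa_*$, and let $\sigma_0=\operatorname{Re}q_+(\kappa_0)$. Then $h_2$ extends holomorphically to $\operatorname{Re}q>\max(\sigma_0-\frac12,0)$ and $\kappa$ near $\kappa_0$. If $\kappa=\kappa_0>\kappa_*$, then*
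$$v_0-\frac1{\Lambda_\kappa(1)\,r}\in V_\sigma,\qquad v_2-2\operatorname{Re}\Big(\frac{h_2(q_+,\kappa)}{\Lambda_\kappa'(q_+)}\,r^{-q_+}\Big)\in V_{\sigma'} \tag{11}$$
*for some $\sigma<1$ and $\sigma'<\sigma_0$.*

*Proof.* For smooth $\gamma$ and $\operatorname{Re}q\ge0$,
$$\Big|\int_0^1u^q\sqrt{1-u^2}\,\gamma(u)\,du\Big|\le C\|\gamma\|_{C^3}(1+|q|)^{-3/2}. \tag{12}$$
For constant $\gamma$ this follows from Stirling's formula. When $\gamma(1)=0$ it follows from two integrations by parts.

Because $\mu_\lambda(1)=1$, estimate (12) applies to $\Lambda_\kappa-\omega$ and to $\Lambda_\kappa-\Lambda_{\lambda(r)}$. Thus, in $\operatorname{Re}q\ge0$ and uniformly for $\kappa$ near $\kappa_0$,
$$|\Lambda_\kappa(q)|\ge C^{-1}|q|^{-1/2}\ \text{ for large }|q|,\qquad|\Lambda_\kappa(q)-\Lambda_{\lambda(r)}(q)|\le Cr(1+|q|)^{-3/2}. \tag{13}$$

By Lemma 3, $v_i\in V_\sigma$ for large $\sigma$. Multiplying (9) by $p^{q-2}$ and integrating gives
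$$h_i(q,\kappa)=\int_0^1g_i(p)p^{q-2}dp+\int_0^1v_i(r)r^{q-1}\big(\Lambda_\kappa(q)-\Lambda_{\lambda(r)}(q)\big)\,dr. \tag{14}$$
The first term continues to $\operatorname{Re}q>0$ and is $O(|q|^{-3/2})$ at infinity. For $i=2$ it is holomorphic there. For $i=0$ its only singularity is a simple pole at $1$ with residue $1$; to see this, subtract the beta integral $\int_0^1 p^{q-2}\sqrt{1-p^2}\,dp$ and use (12).

Suppose that $v_i\in V_\sigma$, and let $\sigma'>\max(\sigma-1,0)$. By (13) and the Cauchy-Schwarz inequality, the second term of (14) is holomorphic and $O((1+|q|)^{-3/2})$ for $\operatorname{Re}q\ge\sigma'$. Hence $\hat v_i=h_i/\Lambda_\kappa$ is meromorphic there and $O(|q|^{-1})$ at infinity. If it has no poles in this half-plane, the Paley-Wiener theorem gives $v_i\in V_{\sigma'}$. A simple pole at an interior point $q_0$ is removed by subtracting a multiple of $r^{-q_0}$, whose transform is $1/(q-q_0)$.

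For $\kappa$ near $\kappa_0$, the function $\Lambda_\kappa$ has no zeros in $\operatorname{Re}q\ge\sigma_0+\frac12$. Finitely many steps of the preceding argument show that $v_2$ is bounded in $V_{\sigma_0+1/2}$, uniformly in $\kappa$. By the Neumann series for (3), $v_2(r)$ is holomorphic in $\kappa$. So (14) gives the asserted extension.

When $\kappa>\kappa_*$, one more step crosses the zeros $q_\pm$ and gives the formula for $v_2$. For $v_0$ the first pole encountered is $q=1$, since $\sigma_0<1$. This gives the other formula. $\square$

THEOREM 7. *There is an $a>0$ for which $\det M_{K_\eta}$ changes sign infinitely often as $\eta\to0$.*

*Proof.* Take $\kappa$ slightly larger than $\kappa_*$. By (11) we may change the order of integration in (10). With $r=\varepsilon x$, this gives
$$m_{ij}=\varepsilon^{j+2}\int_0^1v_i(\varepsilon x)\,x^{j+1}\big(Q_j(x)+o(1)\big)\,dx,$$
where $o(1)$ is uniform in $x$ and
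$$Q_j(x)=\int_0^1u^j\sqrt{1-\kappa x^2u^2}\;\mu_\kappa(u^2)\frac{du}{\sqrt{1-u^2}} .$$
Put $I_j(q)=\int_0^1x^{j+1-q}Q_j(x)\,dx$. If $v\in V_\sigma$ and $\sigma<2$, then $\int_0^1|v(\varepsilon x)|\,x\,dx=O(\varepsilon^{-\sigma})$. Hence (11) yields
$$\det(m_{ij})=\frac{2\varepsilon^5}{\Lambda_\kappa(1)}\Big[\operatorname{Re}\Big(\frac{\Phi(q_+,\kappa)}{\Lambda_\kappa'(q_+)}\,\varepsilon^{-q_+}\Big)+o\big(\varepsilon^{-\operatorname{Re}q_+}\big)\Big], \tag{15}$$
where
$$\Phi(q,\kappa)=h_2(q,\kappa)\big(I_0(1)I_2(q)-I_2(1)\tilde I_0(q)\big),$$
$$\tilde I_0(q)=\frac{\Lambda_\kappa(2)-\Lambda_\kappa(q)}{2-q}+\int_0^1x^{1-q}\big(Q_0(x)-Q_0(0)\big)\,dx .$$
Here we used $Q_0(0)=\Lambda_\kappa(2)$, which implies $\tilde I_0(q_+)=I_0(q_+)$. Since $q_+$ is not real, it remains to choose $\kappa$ so that $\Phi(q_+,\kappa)\ne0$.

We do this by analytic continuation from $\kappa=0$. The functions $\tilde I_0$ and $I_2$ are holomorphic for $-1<\operatorname{Re}q<4$ and $\kappa$ near $[0,\frac12]$. By Lemma 6, $\Phi$ is holomorphic near the curve $(q_+(\kappa),\kappa)$, $0\le\kappa\le\kappa_*$. It is real for real arguments.

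At $\kappa=0$ we have $\lambda(r)\equiv0$, $Q_0\equiv0$ and $Q_2\equiv\Lambda_0(4)$. So (4) and (14) give
$$\Phi(2,0)=-\tfrac13\Lambda_0(4)\Lambda_0'(2)\int_0^1p^2\sqrt{1-p^2}\,dp\ne0 .$$
The simple zero $q_+$ is analytic in $\kappa\in[0,\kappa_*)$. Therefore $\Phi(q_+,\kappa)$ has only isolated zeros in that interval.

The symmetric expression $\Phi(q_+,\kappa)^2+\Phi(q_-,\kappa)^2$ is holomorphic in $\kappa$ near $\kappa_*$. It is positive at points arbitrarily close to $\kappa_*$ on the left. Hence it is nonzero for all $\kappa$ slightly larger than $\kappa_*$. For these $\kappa$ its two terms are conjugate, so $\Phi(q_+,\kappa)\neq0$. $\square$

## 4. A negative solution to the perimeter problem in $\mathbb R^3$

We recall the parity of Fitzpatrick and Pejsachowicz [FP2]. It assigns $\pm1$ to each continuous path $(A_\tau)_{0\le\tau\le1}$ of Fredholm operators of index zero between real Banach spaces, provided that $A_0$ and $A_1$ are invertible. It equals $1$ for a path of isomorphisms, and $\operatorname{sgn}(\det A_0\det A_1)$ in finite dimensions. It is multiplicative under direct sums and composition, and invariant under homotopies with invertible ends.

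Their bifurcation theorem [FP1] is as follows. *Let $F(\tau,f)$ be a $C^1$ map near $[0,1]\times\{0\}$ with $F(\tau,0)=0$. If $D_fF(\tau,0)$ is such a path and has parity $-1$, then every neighborhood of $[0,1]\times\{0\}$ contains a zero of $F$ with $f\ne0$.*

THEOREM 8. *There are origin-symmetric convex bodies $K$ and $L$ in $\mathbb R^3$, with real-analytic boundaries of positive Gauss curvature, such that $K\cap H$ and $L\cap H$ have the same perimeter for every plane $H$ through the origin, while $K$ is a body of revolution and $L$ is not. In particular, $K$ and $L$ are not congruent.*

*Proof.* *Step 1: a path of regular bodies.* By Theorem 7, choose $a$ and $\eta_0<\eta_1$ so that $\det M_{K_\eta}$ has opposite signs at $\eta_0$ and $\eta_1$. We return to the variable $r$ of Section 2. Fix $0<r_1<r_2$ and $\chi\in C_c^\infty(r_1,r_2)$ with $\chi=1$ near the conical parts of all $K_\eta$, $\eta_0\le\eta\le\eta_1$. With $\psi_\delta$ a nonnegative mollifier, replace the function $\varphi_\eta$ of $K_\eta$ by
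$$\varphi_\eta+\chi\cdot(\varphi_\eta*\psi_\delta-\varphi_\eta+\delta r^2).$$
This function is smooth. Near the conical parts its second derivative is at least $2\delta$. On the rest of the support of $\chi$, it is a $C^2$-small perturbation of a function with positive second derivative. For small $\delta$ we therefore obtain regular admissible bodies, whose radial functions form a continuous path in $\mathcal X_0$.

As $\delta\to0$, these functions converge to $\varphi_\eta$ in $C^1$, and their second derivatives converge boundedly almost everywhere. By (2), (3), (8) and dominated convergence, the matrices converge to $M_{K_\eta}$. Fix a small $\delta$ and reparametrize by $\tau\in[0,1]$. We get radial functions $\rho_\tau$, with associated operators $A_\tau,E_\tau,\mathcal A_\tau$ and matrices $M_\tau$, such that $\det M_0\det M_1<0$.

*Step 2: parity.* By Lemma 4, the second component of $\mathcal A_\tau^{-1}(g,\beta)$ has the form $C_\tau g+M_\tau\beta$. Apply in turn $\mathcal A_\tau^{-1}$, then $A_\tau\oplus\mathrm{Id}$, and then the isomorphism $(g,\gamma)\mapsto(g-E_\tau\gamma,\gamma)$. The composition is
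$$(g,\beta)\mapsto(g,\;C_\tau g+M_\tau\beta).$$
So on $\mathcal X_4$ the path $A_\tau$ has invertible ends and parity $-1$. On $\mathcal X_0$ it consists of isomorphisms.

By Lemma 1, these properties persist under small perturbations of the path in $\mathcal X_0$, as does positive curvature. Admissibility is no longer needed, so we may assume that $\rho_\tau$ is a polynomial in $\tau$ and $x_3^2$.

The radial functions $((1-t)/\rho_\tau+t)^{-1}$, $0\le t\le1$, belong to regular bodies and give the unit ball at $t=1$. There the derivative of $P$ is the isomorphism $\mathrm R$. By the analytic Fredholm theorem, for $\tau=0$ and $\tau=1$ the derivative is invertible for all but finitely many $t$. Taking a small $t$, we may also assume that $A_0$ and $A_1$ are invertible on all of $\mathcal X$. The path remains real-analytic in $(\tau,x)$.

*Step 3: bifurcation.* Since the path is compact and consists of Fredholm operators,
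$$\|f\|_{H^{24}}\le C\big(\|A_\tau f\|_{\mathcal Y}+\|f\|_{H^{23}}\big)$$
uniformly in $\tau$. Functions in $\mathcal X_m$ contain only spherical harmonics of degree at least $m$. Hence, for some $m_0$, every $A_\tau$ is injective, and so invertible, on each closed sum of spaces $\mathcal X_m$ with $m\ge m_0$.

Let $m$ be the largest multiple of 4 for which the parity on $\mathcal X_m$ is $-1$. The parity is then also $-1$ on the closed sum $\mathcal X_0\oplus\mathcal X_m\oplus\mathcal X_{2m}\oplus\cdots$. This sum consists of the functions in $\mathcal X$ invariant under $\vartheta\mapsto-\vartheta$ and $\vartheta\mapsto\vartheta+2\pi/m$, and $P$ preserves these symmetries. Apply the bifurcation theorem on this space to
$$F(\tau,f)=P(\rho_\tau+f)-P(\rho_\tau).$$
We obtain $\tau_n\to\bar\tau$ and $f_n\to0$, with $f_n\ne0$, such that $P(\rho_{\tau_n}+f_n)=P(\rho_{\tau_n})$.

Take $n$ large, and let $K$ and $L$ have radial functions $\rho_K=\rho_{\tau_n}$ and $\rho_L=\rho_{\tau_n}+f_n$. Both are convex with positive curvature, since $\mathcal X\subset C^2$. Their central sections have equal perimeters.

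By the inverse function theorem, $P$ is injective near $\rho_{\bar\tau}$ in $\mathcal X_0$. So $L$ is not a body of revolution about the $x_3$-axis. If $L$ had another axis of revolution, rotation by $2\pi/m$ would produce a second one. Then $L$ would be a ball, which has just been excluded.

*Step 4: analyticity of $L$.* We use the parameter trick of Angenent [A]. Let $\Pi$ be the projection onto harmonics of degree at most $d$, with $d$ so large that $\Pi$ is injective on $\ker A_{\bar\tau}$. At $\rho_{\bar\tau}$, the derivative of the analytic map $\rho\mapsto(P(\rho),\Pi\rho)$ on $\mathcal X$ is injective and has closed range. The map therefore has a local analytic left inverse $\Theta$. For large $n$ and rotations $U$ near the identity,
$$\rho_L\circ U=\Theta\big(P(\rho_K)\circ U,\;(\Pi\rho_L)\circ U\big).$$
The functions $P(\rho_K)$ and $\Pi\rho_L$ are real-analytic on $S^2$, so the right side is analytic in $U$. Hence $\rho_L$ is real-analytic. $\square$

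The body $L$ is neither a polytope nor a body of revolution, so Theorem 8 is consistent with the uniqueness theorems mentioned in the introduction. By Lemma 1 and the inverse function theorem, no such pair exists in a small $\mathcal X$-neighborhood of the unit ball.

## 5. Related problems

Theorem 8 does not decide whether an origin-symmetric convex body in $\mathbb R^3$ whose central sections all have the same perimeter is a ball.

In $\mathbb R^n$, one can ask whether the $i$th intrinsic volumes of the $j$-dimensional central sections determine an origin-symmetric convex body, for $1\le i<j<n$. Theorem 8 settles the only case with $n=3$, and we make no claim for $n\ge4$. The corresponding comparison question, the Busemann-Petty problem for surface area, was answered negatively for $n\ge14$ by König and Koldobsky [KK].
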